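\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\supp}{\operatorname{supp}}

\title{Local Rigidity, Finite Presentations, and\\ Thompson's Group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Similarity moduli at fixed points are used to study groups of piecewise linear homeomorphisms of the interval. It is proved that a finitely presented group of such homeomorphisms is either free abelian or contains a copy of Thompson's group $F$. This settles the finitely presented case of the Brin--Sapir conjecture, with ``elementary amenable'' improved to ``abelian.'' Type $\FP_2$ is enough.

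The main step is a rigidity statement. In a group that omits $F$, the modulus of an element at an end of the interval is determined by its germ at any one of certain interior points.

Applications are given to groups acting on the circle, to order preserving local similarities of ultrametric spaces, and to groups that can be conjugated into their own commutator subgroups.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

This paper studies the subgroup structure of Thompson's group $F$. More generally, it concerns the group $\PL(I)$ of increasing, piecewise linear homeomorphisms of $I=[0,1]$ with finitely many breakpoints.

A notion of local rigidity appears in Hughes's study \cite{Hug} of groups of local similarities of compact ultrametric spaces. There an action is called \emph{locally rigid} if an element that fixes a point with similarity modulus $1$ is the identity near that point. Under this condition a germ at a fixed point is recorded by a single number. The group $F$ appears in \cite{Hug} as the group of order preserving local similarities of the end space of the binary tree, and it acts locally rigidly. Hughes used the condition to obtain Hausdorff groupoids and $C^*$-algebras. Here a similar property of piecewise linear maps is used, one side of a point at a time, to compare the moduli of a single element at different points.

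This work addresses a conjecture of Brin and Sapir \cite{Bri05,Sap,BBM}: every subgroup of $F$, or of $\PL(I)$, is elementary amenable or contains a copy of $F$.

\subsection{Finite presentations}

The subgroups of $\PL(I)$ that omit $F$ form a large class. Bleak \cite{Ble08} classified the solvable ones, and Brin \cite{Bri05} constructed elementary amenable ones that are not solvable. Bleak, Brin and Moore \cite{BBM} then found finitely generated elementary amenable subgroups of $F$ whose classes are unbounded in the ordinal $\epsilon_0$. It is natural to ask whether any nonabelian group that omits $F$ can be finitely presented. The answer is no.

\begin{theorem}\label{thm:main}
If $G\leq\PL(I)$ is finitely presented, or merely of type $\FP_2$, then either $G$ is free abelian or $G$ contains a subgroup isomorphic to $F$.
\end{theorem}

In particular, the Brin--Sapir conjecture holds for finitely presented groups. The conjecture for arbitrary finitely generated groups is not proved here.

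A general result of the same shape is that every nonabelian subgroup of $F$ contains $\bz\wr\bz$; see Guba and Sapir \cite{GuS}. Finiteness properties have been studied for special classes of subgroups. Examples are the groups with independent slopes at the two ends of the interval, treated by Bieri, Neumann and Strebel \cite{BNS}, and the closed subgroups of $F$, treated by Golan \cite{Gol}. Theorem~\ref{thm:main} has no hypothesis on slopes, breakpoints or the form of the action. We know of no earlier proof of it, even for subgroups of $F$.

\subsection{The modulus at an end}

Theorem~\ref{thm:main} is deduced from a result about all finitely generated groups that omit $F$. An \emph{orbital} of $G\leq\PL(I)$ is a component of the set of points moved by $G$. A point $y\in(0,1)$ is a \emph{terminal point} of $g\in\PL(I)$ if $g$ is the identity on some right neighborhood of $y$, but on no left neighborhood.

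\begin{theorem}\label{thm:structure}
Let $G\leq\PL(I)$ be finitely generated and contain no copy of $F$. Let $J=(\alpha,\omega)$ be an orbital on which the action of $G$ is not abelian, and let $\chi(g)$ be the logarithm of the left derivative of $g$ at $\omega$. Then
\begin{enumerate}
\item $\chi(G)$ is infinite cyclic;
\item some element of $[G,G]$ has a terminal point $y\in J$ whose stabilizer $G_y$ lies in $\ker\chi$;
\item there do not exist a finitely generated $H\leq\ker\chi$ and a $t\in G$ with $\chi(t)\neq0$ such that
\[
t^{-1}Ht\leq H\quad\text{and}\quad\ker\chi=\bigcup_{n\geq0}t^nHt^{-n};
\]
\item every group of type $\FP_2$ that maps onto $G$ contains a nonabelian free group.
\end{enumerate}
\end{theorem}

The heart of the theorem is item (2). It says that $gy\mapsto\chi(g)$ is a well-defined height function on an orbit of terminal points. A finitely generated subgroup of $\ker\chi$ can have terminal points at only finitely many heights, and this gives (3).

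Three published theorems are used in the proofs of Theorems~\ref{thm:main} and~\ref{thm:structure}: Brin's Ubiquity Theorem, the theorem of Brin and Squier on free subgroups, and the splitting theorem of Bieri and Strebel. They are stated in Section~\ref{subsec:recollections}. Some other ideas have precedents. Counting orbits of breakpoints is a device of Bleak, Brough and Hermiller \cite{BBH}. Item (1) is close to Bleak's analysis of balanced groups \cite{Ble08,Ble09}. The groups that cause the difficulty in item (2) belong to the laminar actions studied by Brum, Matte Bon, Rivas and Triestino \cite{BMRT}, although their theory is not needed here.

\subsection{Consequences}

One way to seek a counterexample to the Brin--Sapir conjecture is to look for a group that reappears inside its own commutator subgroup, as $F$ does. No counterexample arises in this way by a piecewise linear conjugation.

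\begin{corollary}\label{cor:self}
Let $H\leq\PL(I)$ be nontrivial and finitely generated. If $sHs^{-1}\leq[H,H]$ for some $s\in\PL(I)$, then $H$ contains a copy of $F$.
\end{corollary}

The next result applies in particular to subgroups of Thompson's group $T$.

\begin{corollary}\label{cor:circle}
A group of type $\FP_2$ of orientation preserving, piecewise linear homeomorphisms of the circle is virtually abelian, or contains a copy of $F$, or contains a nonabelian free group.
\end{corollary}

Finally, we return to the setting of \cite{Hug}.

\begin{corollary}\label{cor:ultra}
Let $X$ be a compact ultrametric space with a total order in which every ball is convex. A group of type $\FP_2$ of order preserving local similarities of $X$ is free abelian or contains a copy of $F$.
\end{corollary}

\subsection{Guide}

Section~\ref{sec:moduli} fixes terminology and recalls the results that are quoted. Section~\ref{sec:discrete} gives a criterion for the moduli at a point to be commensurable. Section~\ref{sec:anchors} introduces the interior points at which $\chi$ can be detected and proves Theorem~\ref{thm:structure}(1). The rest of Theorem~\ref{thm:structure}, and Theorem~\ref{thm:main}, are proved in Section~\ref{sec:heights}. The corollaries are in Section~\ref{sec:misc}, together with a remark on amenability and examples showing that the hypotheses are needed.

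Groups act on the left throughout. For the basic properties of $F$ and $T$, see \cite{CFP}.

\section{Moduli and local rigidity}\label{sec:moduli}

\subsection{One-sided moduli}

For $g\in\PL(I)$, put $\supp g=\{x\in I\mid gx\neq x\}$. The support of a subgroup is the union of the supports of its elements. The orbitals of $g$ are those of $\langle g\rangle$; there are finitely many of them.

An orbital $J$ of a subgroup $G$ is a $G$-invariant open interval whose endpoints are fixed by $G$. The orbit of any point of $J$ accumulates at both endpoints of $J$, because the infimum and supremum of an orbit are fixed by $G$.

\begin{definition}
If $gx=x$, then $m_-(g,x)$ and $m_+(g,x)$ denote the logarithms of the left and right derivatives of $g$ at $x$. They are the \emph{one-sided moduli} of $g$ at $x$.
\end{definition}

\begin{lemma}[Local Rigidity]\label{lem:rigid}
Let $G\leq\PL(I)$ and $x\in I$.
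\begin{enumerate}
\item The maps $m_\pm(\cdot,x)\colon G_x\to\br$ are homomorphisms.
\item For $g\in G_x$, the following are equivalent: $m_+(g,x)=0$; $g$ is the identity on a right neighborhood of $x$; fixed points of $g$ accumulate at $x$ from the right. The same holds on the left.
\item If $J$ is an orbital of $G$ and $b\in[G,G]$, then the closure of $J\cap\supp b$ is contained in $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is the chain rule. The second holds because $g$ is affine on a small interval on each side of $x$. The third follows by applying the first two at the endpoints of $J$.
\end{proof}

\begin{lemma}\label{lem:terminal}
\begin{enumerate}
\item If $y$ is a terminal point of $g$ and $h\in\PL(I)$, then $hy$ is a terminal point of $hgh^{-1}$.
\item If $H\leq\PL(I)$ is finitely generated, then the terminal points of all elements of $H$ lie in finitely many $H$-orbits.
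\end{enumerate}
\end{lemma}

\begin{proof}
The first item is clear from the definition. For the second, note that a terminal point of $h$ is a breakpoint of $h$. Write $h=s_n\cdots s_1$ with each $s_i$ in a fixed finite, symmetric generating set. If $y$ is a breakpoint of $h$, then $s_{i-1}\cdots s_1y$ is a breakpoint of $s_i$ for some $i$. The generators have only finitely many breakpoints.
\end{proof}

\subsection{Recollections}\label{subsec:recollections}

\begin{theorem}[Brin \cite{Bri99}]\label{thm:brin}
Let $(p,q)$ be an orbital of $H\leq\PL(I)$. If there is an $h\in H$ for which exactly one of $m_+(h,p)$ and $m_-(h,q)$ is zero, then $H$ contains a copy of $F$.
\end{theorem}

\begin{theorem}[Brin and Squier \cite{BrS}]\label{thm:brinsquier}
The group $\PL(I)$ has no nonabelian free subgroup.
\end{theorem}

\begin{theorem}[Bieri and Strebel \cite{BiS}]\label{thm:bieristrebel}
Let $\Gamma$ be a group of type $\FP_2$ with no nonabelian free subgroup, and let $\psi\colon\Gamma\to\bz$ be an epimorphism. Then there are a finitely generated $H\leq\ker\psi$ and a $t\in\Gamma$ with $\psi(t)=\pm1$ such that $t^{-1}Ht\leq H$ and $\ker\psi=\bigcup_{n\geq0}t^nHt^{-n}$.
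\end{theorem}

Theorem A of \cite{BiS} expresses $\Gamma$ as an HNN extension with a finitely generated base in $\ker\psi$. The form above follows because an HNN extension in which both associated subgroups are proper contains a nonabelian free group.

\medskip
\emph{In Sections~\ref{sec:discrete}, \ref{sec:anchors} and \ref{subsec:structure}, the group $G$, the orbital $J=(\alpha,\omega)$ and the homomorphism $\chi=m_-(\cdot,\omega)$ are as in Theorem~\ref{thm:structure}.}
\medskip

Note that $\chi\neq0$. Otherwise the finitely many generators of $G$ would all be the identity on a left neighborhood of $\omega$.

\section{Commensurability of moduli}\label{sec:discrete}

The aim of this section is to show that two moduli at a point are commensurable, provided $G$ has elements of small support near that point.

\begin{definition}
Let $U\subseteq J$ be an open interval. An element $k\in G$ is \emph{confined to $U$} if $J\cap\supp k$ is nonempty and its closure is contained in $U$. Nothing is required of $k$ outside $J$.
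\end{definition}

\begin{lemma}[No Small Shifts]\label{lem:shift}
If some element of $G$ is confined to $U$, then there exists $\eta>0$ such that no $u\in G$ satisfies $0<ux-x<\eta$ for all $x\in U$.
\end{lemma}

\begin{proof}
Let $k$ be confined to $U$, and let $Z\subseteq U$ be the finite set of endpoints of the orbitals of $k$ in $J$. Choose $\eta>0$ smaller than the distance between any two points of $Z$, and smaller than the distance from $Z$ to the complement of $U$.

Let $[p,q]$ be a component of the closure of $J\cap\supp k$, and write
\[
Z\cap[p,q]=\{p=z_0<z_1<\dots<z_n=q\}.
\]
Then each $(z_{i-1},z_i)$ is an orbital of $k$, and $k$ is the identity on $[p-\eta,p]$ and on $[q,q+\eta]$.

Suppose $u\in G$ satisfies $0<ux-x<\eta$ on $U$, and put $k'=uku^{-1}$. For $1\leq i\leq n$, the interval $(uz_{i-1},uz_i)$ is an orbital of $k'$, and
\[
uz_{i-1}<z_i<uz_i .
\]
Hence, $k'$ moves $z_1,\dots,z_n$ and every point of $(q,uq)$. It follows that every point of $(p,uq)$ is moved by $k$ or by $k'$.

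Both elements fix $p$, since $u^{-1}p\in(p-\eta,p)$. Both fix $uq$, since $uq\in(q,q+\eta)$. Thus, $(p,uq)$ is an orbital of $\langle k,k'\rangle$. But $m_+(k,p)\neq0$ and $m_-(k,uq)=0$. By Theorem~\ref{thm:brin}, $G$ contains a copy of $F$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:commensurable}
Let $z\in(\alpha,\omega]$. Suppose that for every sufficiently small $\epsilon>0$ some element of $G$ is confined to $(z-\epsilon,z)$. Then $m_-(b,z)$ and $m_-(c,z)$ are linearly dependent over $\mathbb{Q}$ for all $b,c\in G_z$.
\end{proposition}

\begin{proof}
Suppose not. After replacing $b$ and $c$ by their inverses if necessary, their left derivatives at $z$ are numbers $\beta,\gamma\in(0,1)$ with $\log\beta/\log\gamma$ irrational. Choose a small $\epsilon>0$ such that $b$ and $c$ are affine on $[z-\epsilon,z]$. Let $\eta$ be given by Lemma~\ref{lem:shift} for $U=(z-\epsilon,z)$.

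By irrationality, there are positive integers $i,j$ such that $\theta=\gamma^j\beta^{-i}$ satisfies $0<(1-\theta)\epsilon<\eta$. The map $c^j$ takes $[z-\epsilon,z]$ affinely onto $[z-\gamma^j\epsilon,z]$. This interval is contained in $[z-\beta^i\epsilon,z]$, on which $b^{-i}$ is affine. Therefore, $u=b^{-i}c^j$ satisfies
\[
ux-x=(1-\theta)(z-x)\in(0,\eta)\quad\text{for all } x\in U.
\]
This contradicts the choice of $\eta$.
\end{proof}

\section{Anchors}\label{sec:anchors}

We now single out the points of $J$ at which local rigidity reaches all the way to $\omega$.

\begin{definition}
A point $x\in J$ is an \emph{anchor} if some $a\in G$ fixes $x$ and moves every point of $(x,\omega)$.
\end{definition}

The set of anchors is $G$-invariant. It may be empty, as it is for the usual action of $\bz\wr\bz$.

\begin{lemma}\label{lem:exist}
If some $c\in G$ with $\chi(c)\neq0$ fixes a point of $J$, then there is an anchor.
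\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rigid}(2), the fixed points of $c$ in $J$ do not accumulate at $\omega$. Hence, there is a largest one, and it is an anchor.
\end{proof}

\begin{lemma}[Rigidity at a Distance]\label{lem:distance}
If $g\in G$ is the identity on a right neighborhood of an anchor, then $\chi(g)=0$.
\end{lemma}

\begin{proof}
Let $x$ be the anchor and let $a$ be as in the definition. Then $(x,\omega)$ is an orbital of $\langle a,g\rangle$, and $m_+(g,x)=0$. Since $G$ contains no copy of $F$, Theorem~\ref{thm:brin} gives $m_-(g,\omega)=0$.
\end{proof}

Applied to $h^{-1}g$, the lemma shows that two elements $g,h\in G$ with the same germ at an anchor have the same modulus at $\omega$. In the language of \cite{Hug}, $\chi$ descends to a cocycle on the part of the germ groupoid that lies over the anchors.

\begin{lemma}\label{lem:anchors}
Let $x$ be an anchor.
\begin{enumerate}
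\item Anchors accumulate at $\omega$, and they accumulate at $x$ from the right.
\item For every $\delta>0$ with $x+\delta<\omega$, some element of $G$ is confined to $(x,x+\delta)$.
\item Some element of $[G,G]$ moves $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\in G$ fix $x$ and move every point of $(x,\omega)$. Replacing $a$ by its inverse if necessary, assume $a^nz\to x$ for every $z\in(x,\omega)$.

(1) The orbit of $x$ consists of anchors and accumulates at $\omega$. If $x'>x$ is an anchor, then the anchors $a^nx'$ decrease to $x$.

(2) Choose $b\in[G,G]$ acting nontrivially on $J$, and let $C$ be the closure of $J\cap\supp b$. By Lemma~\ref{lem:rigid}(3), $C$ is a compact subset of $J$. The orbit of $x$ accumulates at $\alpha$, so there is an $h\in G$ with $h^{-1}x<\min C$. Then $hC\subseteq(x,\omega)$, and $a^nhC\subseteq(x,x+\delta)$ for large $n$. The conjugate of $b$ by $a^nh$ is the required element.

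(3) Suppose $[G,G]$ fixes $x$. Choose $g\in G$ with $gx>x$. Then
\[
agx=g\,(g^{-1}aga^{-1})\,ax=gx,
\]
although $a$ has no fixed point in $(x,\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}(1)]
We check the hypothesis of Proposition~\ref{prop:commensurable} at $z=\omega$. If there is an anchor, it holds by Lemma~\ref{lem:anchors}(1) and (2).

If there is no anchor, choose $c\in G$ with $\chi(c)\neq0$. By Lemma~\ref{lem:exist}, $c$ has no fixed point in $J$. Let $b\in[G,G]$ act nontrivially on $J$. By Lemma~\ref{lem:rigid}(3), suitable conjugates $c^nbc^{-n}$, $n\in\bz$, are confined to arbitrarily small intervals $(\omega-\epsilon,\omega)$.

Thus, $\chi(G)$ is a nonzero, finitely generated subgroup of $\br$ of rank one.
\end{proof}

\section{Heights of terminal points}\label{sec:heights}

\subsection{The proof of Theorem~\ref{thm:structure}}\label{subsec:structure}

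\begin{proposition}\label{prop:stabilizer}
Let $(l,r)$ be an orbital of an element $b\in[G,G]$. If $(l,r)$ contains an anchor, then $G_r\leq\ker\chi$.
\end{proposition}

\begin{proof}
We have $r\in J$ by Lemma~\ref{lem:rigid}(3), and $m_-(b,r)\neq0$ by Lemma~\ref{lem:rigid}(2). The images of an anchor in $(l,r)$ under the powers of $b$ are anchors that accumulate at $r$ from the left. By Lemma~\ref{lem:anchors}(2), Proposition~\ref{prop:commensurable} applies at $z=r$.

Let $c\in G_r$. There are then integers $i\neq0$ and $j$ such that
\[
i\,m_-(c,r)+j\,m_-(b,r)=0 .
\]
By local rigidity, $d=c^ib^j$ is the identity on some interval $(r-\epsilon,r)$. This open interval contains an anchor, so $\chi(d)=0$ by Lemma~\ref{lem:distance}. Since $\chi(b)=0$, it follows that $i\chi(c)=0$.
\end{proof}

The point $r$ in this proposition need not be a terminal point of $b$, because $b$ may act nontrivially just to the right of it. The next proof deals with this by moving to the right until a terminal point is reached.

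\begin{proof}[Proof of Theorem~\ref{thm:structure}(2)]
\emph{Case 1. There is no anchor.} Choose $b\in[G,G]$ acting nontrivially on $J$, and put $y=\sup(J\cap\supp b)$. By Lemma~\ref{lem:rigid}(3), $y$ lies in $J$ and is a terminal point of $b$. Lemma~\ref{lem:exist} shows that $G_y\leq\ker\chi$.

\smallskip
\emph{Case 2. There is an anchor.} By Lemma~\ref{lem:anchors}(3), some $b\in[G,G]$ moves an anchor. Let $(l,r)$ be the rightmost orbital of $b$ that contains an anchor. Then $r\in J$, anchors accumulate at $r$ from the left, and $b$ fixes every anchor greater than $r$. Put
\[
r'=\inf\{x\mid x\text{ is an anchor and }x>r\}.
\]
By Lemma~\ref{lem:anchors}(1), $r\leq r'<\omega$, and anchors accumulate at $r'$ from the right whether or not the infimum is attained. These anchors are fixed by $b$. Hence, $b$ is the identity on a right neighborhood of $r'$ by Lemma~\ref{lem:rigid}(2).

Let
\[
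y=\sup\{z<r'\mid bz\neq z\}.
\]
Then $r\leq y\leq r'$, and $y$ is a terminal point of $b$. There is no anchor strictly between $r$ and $y$, so
\[
r=\sup\{x\mid x\text{ is an anchor and }x<y\}.
\]
Since the set of anchors is $G$-invariant, every element of $G$ that fixes $y$ also fixes $r$. Therefore, $G_y\leq G_r\leq\ker\chi$ by Proposition~\ref{prop:stabilizer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}(3)]
Suppose that $H$ and $t$ exist. Let $y$ be the terminal point of $b\in[G,G]$ given by item (2). Since $b\in\ker\chi$, we have $t^{-n}bt^n\in H$ for all sufficiently large $n$. By Lemma~\ref{lem:terminal}(1), $t^{-n}y$ is a terminal point of this element.

By Lemma~\ref{lem:terminal}(2), there are integers $i\neq j$ and an $h\in H$ with $ht^{-i}y=t^{-j}y$. Then $t^jht^{-i}$ fixes $y$, while
\[
\chi(t^jht^{-i})=(j-i)\chi(t)\neq0 .
\]
This contradicts item (2).
\end{proof}

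\begin{proof}[Proof of Theorem~\ref{thm:structure}(4)]
Let $\pi\colon\Gamma\to G$ be an epimorphism, where $\Gamma$ is of type $\FP_2$ and has no nonabelian free subgroup. By item (1), a scalar multiple of $\chi\pi$ is an epimorphism $\psi\colon\Gamma\to\bz$, and $\pi(\ker\psi)=\ker\chi$. Let $H$ and $t$ be given by Theorem~\ref{thm:bieristrebel}. Then $\pi(H)$ and $\pi(t)$ violate item (3).
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

Let $G\leq\PL(I)$ be of type $\FP_2$; in particular, $G$ is finitely generated. Suppose $G$ is nonabelian and contains no copy of $F$. Some commutator moves a point, and the action of $G$ on the orbital containing that point is not abelian. Theorem~\ref{thm:structure}(4), applied to the identity map of $G$, shows that $G$ contains a nonabelian free group. This contradicts Theorem~\ref{thm:brinsquier}.

Hence, $G$ is abelian or contains a copy of $F$. In the first case it is free abelian, being finitely generated and torsion free. \qed

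\section{Miscellanea}\label{sec:misc}

\subsection{Groups conjugated into their commutator subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:self}]
Let $G=\langle H,s\rangle$ and $N=\bigcup_{n\geq0}s^{-n}Hs^n$. Then $N$ is a normal subgroup of $G$, and $G/N$ is generated by the image of $s$.

The subgroup $sHs^{-1}$ of $[H,H]$ is finitely generated. By Lemma~\ref{lem:rigid}(3), the closure of its support lies in $\supp H$. Therefore, the closure of $\supp H$ lies in $s^{-1}(\supp H)\subseteq\supp G$.

Let $J=(\alpha,\omega)$ be an orbital of $G$ that meets $\supp H$. The endpoints of $J$ are not in $\supp G$, so $J\cap\supp H$ has compact closure in $J$. This has two consequences. First, $J\cap\supp H$ is not $G$-invariant, so the action of $G$ on $J$ is not abelian. Second, $\chi=m_-(\cdot,\omega)$ vanishes on $H$, so $\chi(s)\neq0$ and $\ker\chi=N$.

Thus, the conclusion of Theorem~\ref{thm:structure}(3) fails with $t=s^{-1}$. It follows that $G$ contains a copy of $F$. The commutator subgroup of this copy lies in $N$, and $[F,F]$ itself contains a copy of $F$. Being finitely generated, the latter copy lies in some $s^{-n}Hs^n$.
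\end{proof}

\subsection{The circle}

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
Let $G$ be such a group, and suppose it has no nonabelian free subgroup. By a theorem of Margulis \cite{Mar}, $G$ preserves a Borel probability measure $\mu$ on the circle. The rotation number is then a homomorphism $G\to\br/\bz$ whose kernel $G_0$ fixes the support of $\mu$ pointwise; see \cite{Ghy}.

Suppose some element has irrational rotation number. By Denjoy's theorem for piecewise linear homeomorphisms \cite[Chapter VI]{Her}, all orbits of that element are dense. Hence, $\mu$ has full support, $G_0$ is trivial, and $G$ is abelian.

Otherwise, $G_0$ has finite index because $G$ is finitely generated. Thus, $G_0$ is of type $\FP_2$. Cutting the circle at a point in the support of $\mu$ embeds $G_0$ in $\PL(I)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Ordered ultrametric spaces}

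Recall from \cite{Hug} that a \emph{local similarity} of $X$ is a homeomorphism that restricts, on some ball about each point, to a similarity onto a ball. Corollary~\ref{cor:ultra} follows from Theorem~\ref{thm:main} and the next observation, which is the familiar description of $F$ by tree diagrams.

\begin{proposition}
If $X$ is as in Corollary~\ref{cor:ultra}, then the group of order preserving local similarities of $X$ embeds in $F$.
\end{proposition}

\begin{proof}
Let $B$ be a ball with more than one point. The relation $d(x,y)<\operatorname{diam}B$ divides $B$ into finitely many balls $B_1<\dots<B_n$, with $n\geq2$. Call these the children of $B$. Every ball is reached from $X$ by passing to a child finitely many times.

Assign a standard dyadic interval $D(B)$ to each ball, starting with $D(X)=I$. Given $D(B)$, let $D(B_1)$ be its left half, let $D(B_2)$ be the left half of what remains, and continue in this way, with $D(B_n)$ the final remainder. The assignment is injective. It takes each finite partition of $X$ into balls to a subdivision of $I$, in the same order.

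Let $g$ be an order preserving local similarity. By compactness, $X$ has a finite partition into balls $B$ on each of which $g$ is a similarity onto a ball. Define $\hat g\in F$ to map each $D(B)$ affinely onto $D(gB)$. An order preserving similarity takes children to children in order, so $\hat g$ is unchanged when the partition is refined. It follows that $g\mapsto\hat g$ is a well-defined homomorphism. If $\hat g$ is the identity, then $g$ preserves all sufficiently small balls and is the identity.
\end{proof}

\subsection{Amenability}

\begin{remark}
The group $F$ is not elementary amenable \cite{CFP}. Hence, by Theorem~\ref{thm:structure}(4), every homomorphism from an elementary amenable group of type $\FP_2$ to $\PL(I)$ has abelian image.

A recent preprint \cite{OAI} gives a proof that $F$ is not amenable. With that theorem, the word ``elementary'' can be dropped from the preceding statement. In particular, a finitely presented subgroup of $\PL(I)$ is then amenable if and only if it is abelian. No other statement in this paper depends on \cite{OAI}.
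\end{remark}

\subsection{Examples}

\begin{example}
Finite generation is not enough in Theorem~\ref{thm:main}. The subgroup $\bz\wr\bz$ of $F$ is nonabelian and omits $F$. So do the nonsolvable, elementary amenable groups of \cite{Bri05} and \cite{BBM}. Theorem~\ref{thm:structure}(4) shows that none of these groups is even a quotient of a finitely presented amenable group.
\end{example}

\begin{example}
The interval cannot be replaced by the line. The maps $x\mapsto2x$ and $x\mapsto x+1$ generate a finitely presented, metabelian group that is not abelian. Here local rigidity fails at infinity, where a translation has slope $1$ without being the identity.
\end{example}

\begin{example}
The order cannot be omitted from Corollary~\ref{cor:ultra}. Houghton's group $H_3$ is finitely presented \cite{Bro}, elementary amenable, and not virtually abelian. It embeds in Thompson's group $V$ \cite{Rov}, and so it acts locally rigidly by local similarities on the end space of the binary tree.
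\end{example}

\end{document}
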